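# Quadratic and Quartic Lower Bounds for Universal One-Way Hashing from Arbitrary One-Way Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove lower bounds on the cost of building a universal one-way hash function (UOWHF) from an arbitrary one-way function on $n$ bits. Every fully black-box construction, in the sense of Reingold, Trevisan, and Vadhan, makes $\tilde\Omega(n^2)$ calls and has $\tilde\Omega(n^2)$ output bits. The previous bound, due to Barhum and Holenstein, is $\Omega(n/\log n)$ calls. That bound is tight for regular functions, so irregularity has an inherent polynomial cost.

For *local* reductions, the bounds rise to $\tilde\Omega(n^4)$ calls and $\tilde\Omega(n^3)$ output bits. A local reduction runs the adversary once, and until then it evaluates the one-way function only where the hash of the target does. Since pseudorandom generators need only $O(n^3)$ calls, no such reduction can make UOWHFs as efficient as generators. The constructions may be adaptive and may process the answers in any way.

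## I. Introduction

Universal one-way hash functions were introduced by Naor and Yung [1] as a tool for digital signatures. They are keyed compressing functions for which it is hard to find a collision with a target chosen before the key. Rompel [2] built them from any one-way function; a full proof appears in [3]. Haitner, Holenstein, Reingold, Vadhan, and Wee [4] simplified the construction and obtained output length $\tilde O(n^7)$. Mao, Mazor, and Zhang [5] reduced the number of calls to $O(n^9)$.

A function is *regular* if all its images have equally many preimages. For regular one-way functions, a nearly linear number of calls suffices [6], [7]. Lower bounds begin with Gennaro, Gertner, Katz, and Trevisan [8], whose bound grows with the number of compressed bits. Barhum and Holenstein [9], following Holenstein and Sinha [10], proved that $\Omega(n/\log n)$ calls are necessary even for regular functions. A quadratic bound is known for entropy flattening [11], but this is only one step of the known constructions. To our knowledge, no superlinear bound was known for UOWHFs themselves.

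Pseudorandom generators can be built from any one-way function with $O(n^3)$ calls [12]. A small modification of that construction gives a relaxed UOWHF, which becomes a true one after an inefficient change on a negligible fraction of the inputs [5]. It is natural to ask whether true UOWHFs can be had at the same cost.

In this paper we show that arbitrary one-way functions require a nearly quadratic number of calls. For local reductions we obtain a nearly quartic bound, which answers the last question negatively for this class.

Our adversaries are restricted versions of Simon's collision finder [14]. As in [9], [10], they withhold collisions that could help an inverter. We apply them to a random function whose preimage sets have many different sizes. Enlarging these sets lowers the entropy of the hash value, an effect also exploited by Lin, Trevisan, and Wee [15]. This limits the number of sets on which a collision can depend strongly. The quartic bound needs one more observation. A local reduction can aim its challenge only at sets in a narrow range of sizes, and forbidding all these sets costs no more than forbidding a $\tilde O(1/n)$ fraction of the smaller ones. We prove this by comparing two derivatives, in the manner of Aizenman and Grimmett [16].

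The results have two limitations. First, as in [13], the number of queries of the reduction is a fixed polynomial. We make no claim about reductions whose number of queries grows as the adversary's advantage shrinks. Second, the quartic bound is proved only for local reductions. Related restrictions are used in [17], [18].

Section II gives the definitions and compares the bounds. Section III introduces the random function and its properties. Sections IV and V prove the quadratic and the quartic bound, and Section VI lists what remains open.

## II. Black-Box Constructions

### A. Definitions

Given an oracle $f:\{0,1\}^n\to\{0,1\}^n$, a construction computes functions
$$H^f_k:\{0,1\}^N\to\{0,1\}^M,\qquad k\in\{0,1\}^\kappa,\quad M<N,$$
with at most $B$ adaptive calls to $f$. The numbers $\kappa,N,B$ are polynomially bounded in $n$, and we assume that no query is repeated. We call the inputs of $H^f_k$ *seeds*.

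An adversary chooses a target seed $s$, receives a uniform key $k$, and tries to find $s'\ne s$ with $H^f_k(s')=H^f_k(s)$. Our adversaries fix all but $M+1$ bits of the seeds and choose the remaining bits of the target uniformly. A reduction must handle such adversaries, so we assume from now on that
$$N=M+1.$$
An adversary is then a function $A(k,s)$, and its *advantage* is its success probability for uniform $(k,s)$.

**Definition 1 (Fully Black-Box Construction [13]).** Let $R$ be a randomized oracle algorithm making at most $Q=\mathrm{poly}(n)$ queries. The pair $(H,R)$ is a *fully black-box construction* if the following holds for all sequences $(f_n,A_n)$. Whenever $A_n$ has non-negligible advantage against $H^{f_n}$, the algorithm $R^{f_n,A_n}$ finds a preimage of $f_n(x)$, for uniform $x$, with non-negligible probability.

As usual, $H$ and $R$ use their oracles only at length $n$. Their running times play no role.

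**Definition 2 (Local Reduction).** The reduction $R$ is *local* if it calls $A$ once, at some pair $(k,s)$, and each of its earlier queries to $f$ is also a query of $H^f_k(s)$. Its behavior after the call is unrestricted.

The reduction of [1] has this form, and so does the one for the more efficient of the two constructions in [4]. They evaluate $f$ along the target, and they sample part of the key so that the challenge collides with one of the answers under an auxiliary hash.

### B. Comparison of Bounds

The notations $\tilde O$ and $\tilde\Omega$ hide powers of $\log n$.

| | Calls | Output length |
|---|---|---|
| Known constructions | $O(n^9)$ [5] | $\tilde O(n^7)$ [4] |
| Previous lower bound | $\Omega(n/\log n)$ [9] | none superlinear |
| Theorem 1 (Definition 1) | $\tilde\Omega(n^2)$ | $\tilde\Omega(n^2)$ |
| Theorem 2 (local reductions) | $\tilde\Omega(n^4)$ | $\tilde\Omega(n^3)$ |

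### C. Random Oracles Suffice

**Proposition 1.** Let $(H,R)$ be fully black-box, and for each $n$ take a distribution on pairs $(f,A)$. If the average inversion probability of $R$ is negligible, then so is the average advantage of $A$.

*Proof.* Call these averages $\iota$ and $\alpha$. By Markov's inequality, the pairs with inversion probability above $\sqrt\iota$ have probability at most $\sqrt\iota$. Hence some pair has inversion probability at most $\sqrt\iota$ and advantage at least $\alpha-\sqrt\iota$. Apply Definition 1 to these pairs. ∎

## III. A Random Irregular Function

*Notation.* Throughout, $n$ is large and
$$\Delta=\lceil\log_2^2 n\rceil,\quad \varepsilon=2^{-\Delta},\quad D=\Big\lfloor\frac{n}{12\Delta}\Big\rfloor,\quad \sigma=\Big\lfloor\frac D\Delta\Big\rfloor,\quad \gamma=\frac{12\Delta}{\sigma},\quad \delta=2^{-n/16}.$$
Thus $\varepsilon$ is negligible, $D=\Theta(n/\log^2n)$, and $\gamma=\Theta(\log^6 n/n)$. Our distribution has a parameter $t\in[0,1]$. The symbol $\mathrm{negl}$ denotes a quantity that is negligible uniformly in $t$, and "w.h.p." means with probability $1-\mathrm{negl}$.

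If $X$ is a sum of independent $[0,1]$-valued variables, its variance is at most its mean. Chebyshev's inequality then gives
$$\Pr[X<\tfrac12\mathbb EX]\le 4/\mathbb EX. \tag{1}$$

### A. Types and Cells

**Design of the Distribution.** A *type* is a pair $\tau=(\ell,d)$ of integers, with *level* $0\le\ell\le\Delta$ and *offset* $0\le d<D$. Its *mass* is
$$q_\tau=2^{-n/2+2D\ell+d}\in[2^{-n/2},2^{-n/4}].$$
Under the law $\mu_t$, the level and the offset are independent. The level is $\min\{\mathrm{Poisson}(t),\Delta\}$, and the offset $d$ has probability proportional to $e^{d/\sigma}$. For every function $g$ on types,
$$\sum_\tau \frac{d\mu_t(\tau)}{dt}\,g(\tau)=\sum_{\ell<\Delta}\sum_d\mu_t(\ell,d)\,[g(\ell+1,d)-g(\ell,d)]. \tag{2}$$
A type is *extreme* if $\ell=\Delta$ or $d<\sigma$. The extreme types have total probability at most $1/\Delta!+e^{1-\Delta}=\mathrm{negl}$.

**Lemma 1 (Windows).** Fix $c\ge0$ and a level. Among the types of this level, let
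$$T_0=\{\tau:\varepsilon2^{-\sigma}<cq_\tau\le\varepsilon\},\qquad T_1=\{\tau\text{ not extreme}:\varepsilon<cq_\tau\le1/\varepsilon\}.$$
Then $\mu_t(T_1)\le\gamma\,\mu_t(T_0)$.

*Proof.* Suppose that $T_1$ is nonempty, and let $(\ell,d)$ be its member with the largest offset. Since $|T_1|\le2\Delta$, we have $\mu_t(T_1)\le2\Delta\,\mu_t(\ell,d)$. The types $(\ell,d-j)$ with $2\Delta\le j\le\sigma$ lie in $T_0$. There are at least $\sigma/2$ of them, and each has probability at least $\mu_t(\ell,d)/3$. ∎

A *world* $W$ is sampled in three steps.

1. For each type $\tau$, create an independent Poisson number of *cells* of this type, with mean $(1-\delta)\mu_t(\tau)/q_\tau$. Write $q_i$ for the mass of cell $i$, and put $v=1-\sum_iq_i$.
2. Give each cell $i$ an independent uniform *label* $y_i\in\{0,1\}^n$.
3. Independently, put each point $x\in\{0,1\}^n$ in cell $i$ with probability $q_i$, and leave it *vacant* with probability $v$.

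The function $f$ maps each point to the label of its cell, and it maps vacant points to $0^n$.

By Bernstein's inequality, except with probability $\exp(-2^{\Omega(n)})$, we have $\delta/2\le v\le2\delta$ and each cell $i$ has at most $2q_i2^n$ points. If $v<0$, leave all points vacant. Every quantity averaged below is at most $2^{\mathrm{poly}(n)}$ times a polynomial in the number of cells. The exceptional event therefore changes each formula by at most $\exp(-2^{\Omega(n)})$, and we omit this error.

**Inserting a Cell.** To insert a cell of type $\tau$ into $W$, choose a uniform label $y$. Then form its set of points $P$ by taking each vacant point independently with probability $q_\tau/v$. Call the result $W^+$. To remove a cell, make its points vacant.

A Poisson variable $J$ of mean $a$ satisfies $\mathbb E[Jg(J)]=a\,\mathbb Eg(J+1)$ and $\frac d{da}\mathbb Eg(J)=\mathbb E[g(J+1)-g(J)]$. Applying these identities to each type gives the Mecke and perturbation formulas (see [19]):
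$$\mathbb E\sum_i g(i,W)=(1-\delta)\sum_\tau\frac{\mu_t(\tau)}{q_\tau}\,\mathbb E\,g(\text{new cell},W^+), \tag{3}$$
$$\frac d{dt}\mathbb E\,g(W)=(1-\delta)\sum_\tau\frac1{q_\tau}\frac{d\mu_t(\tau)}{dt}\,\mathbb E[g(W^+)-g(W)]. \tag{4}$$

### B. Counting Preimages

Given a key, a seed $s$ is *valid* if its queries are not vacant and lie in distinct cells. We write $C(s)$ for the set of these cells. Given the list of cells, each new query falls in an independently chosen cell. Hence a fixed seed is w.h.p. valid and uses no cell of extreme type.

Let $Z(w)$ be the number of valid seeds with hash value $w$. When $s$ is given, we write $w=H_k^f(s)$ and $Z=Z(w)$. Expectations involving $s$ are over the world and a uniform pair $(k,s)$, and *invalid seeds contribute zero*.

Fix $W,k,w$ and a label $y$, and put $r=Z(w)$. For a vacant point $x$, let $z_x$ be the number of seeds that become valid with hash value $w$ when $\{x\}$ is inserted as a cell with label $y$. A valid seed uses at most one point of each cell. Therefore, in $W^+$, the value $w$ has exactly
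$$r+S,\qquad S=\sum_{x\in P}z_x,$$
valid preimages. For $a\ge1$ define
$$L(a)=\frac1v\sum_{x\text{ vacant}}\min\{1,z_x/a\}.$$
This function is nonincreasing, and $L(2a)\ge L(a)/2$.

When $r+S\ge1$, the *load* of the new cell is $q_\tau L(r+S)$. The load of any cell of a world is defined by viewing it as inserted into the rest of that world. It depends only on the world, $k$, and $w$. Informally, it measures how much the cell would contribute to the preimages of $w$ if its points were drawn again. A cell is *heavy* if its load is at least $2^{-D}$.

**Lemma 2 (Cells of Small Load).** Fix $W,k,w,y,\tau$ with $r\ge1$. For every $\eta>0$,
$$\mathbb E_P\Big[\frac S{r+S}\,\mathbf 1\{q_\tau L(r+S)\le\eta\}\Big]\le\eta.$$

*Proof.* Let $a$ be the least positive integer with $q_\tau L(a)\le\eta$. The indicator vanishes unless $r+S\ge a$. So the variable is at most $\min\{1,S/a\}\le\sum_{x\in P}\min\{1,z_x/a\}$, whose mean is $q_\tau L(a)$. ∎

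We also need a version of (3) for the cells of the seed itself. For a function $g$ of $(W,k,w,y,x)$, put
$$\langle g\rangle=(1-\delta)\,\mathbb E_{W,k,y}\Big[2^{-N}\sum_w\sum_{x\text{ vacant}}\frac{z_x}v\,g\Big].$$
Inside these brackets, let $b=r+z_x$. Let $S_\tau$ be the sum of $z_{x'}$ over a random set that contains each vacant $x'\ne x$ independently with probability $q_\tau/v$.

Apply (3), and sum over the point $x$ at which the seed uses the new cell. The probability $q_\tau/v$ that $x\in P$ cancels the factor $1/q_\tau$, and we get
$$\mathbb E\sum_{i\in C(s)}g(i)=\sum_\tau\mu_t(\tau)\,\big\langle\mathbb E[g(\text{new cell})\mid x\in P]\big\rangle. \tag{5}$$
Here $g(i)$ may depend on the world, $k$, and $w$. On the right, $w$ has $b+S_\tau$ valid preimages and the new cell has load $q_\tau L(b+S_\tau)$. The functional $\langle\cdot\rangle$ is the same for all types, and $\langle1\rangle\le B$.

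### C. Growth of the Number of Preimages

Let $h(s)$ be the number of heavy cells in $C(s)$, and set
$$\Phi(t)=\mathbb E\ln Z,\qquad m(t)=\mathbb E\,h(s).$$
With $\psi(z)=z\ln z$, we have $\Phi=\mathbb E[2^{-N}\sum_w\psi(Z(w))]$. There are $2^{N-1}$ hash values, and almost all seeds are valid. Jensen's inequality gives $\Phi\ge\ln2-o(1)$, so
$$\tfrac12\le\Phi(t)\le N. \tag{6}$$

**Lemma 3 (Growth).** $\Phi'(t)\ge\frac D2\,m(t)-\mathrm{negl}$.

*Proof.* For $S>0$ write $\psi(r+S)-\psi(r)=S\chi(S)$, where
$$\chi(S)=1+\int_0^1\ln(r+\theta S)\,d\theta.$$
The function $\chi$ is increasing. Since $\theta(r+S)\le r+\theta S\le r+S$, it satisfies
$$\ln(r+S)\le\chi(S)\le1+\ln(r+S). \tag{7}$$
Also, $\mathbb E_P[S\chi(S)]=\sum_x(q_\tau z_x/v)\,\mathbb E\chi(z_x+S_\tau)$. Hence (4) and (2) give
$$\Phi'(t)=\sum_{\ell<\Delta}\sum_d\mu_t(\ell,d)\,\big\langle\mathbb E\chi(z_x+S_{\ell+1,d})-\mathbb E\chi(z_x+S_{\ell,d})\big\rangle.$$

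Fix $\tau=(\ell,d)$. Obtain the cell of type $(\ell+1,d)$ from the cell $P\ni x$ of type $\tau$ by adding each remaining vacant point independently. The probability of adding a point is at least $(4^D-1)q_\tau/v$. In this coupling the difference of the two values of $\chi$ is never negative.

Condition on a heavy $P$, and put $Z=b+S_\tau$. Let $X$ be the sum of $\min\{1,z_{x'}/Z\}$ over the added points. The points of $P$ contribute at most $1/v$ to $L(Z)$, so
$$\mathbb EX\ge(4^D-1)(2^{-D}-q_\tau/v)\ge2^{D-1}.$$
By (1), with probability $1-o(1)$ the added points multiply the number of preimages by at least $2^{D-2}$. By (7), $\chi$ then increases by at least $(D-2)\ln2-1$. So its conditional expected increase is at least $D/2$.

Now sum over the types and use (5). The omitted level $\ell=\Delta$ contributes only $\mathrm{negl}$ to $m(t)$. ∎

### D. Discarding Cells

Discard each cell $i$ independently with a probability $\beta_i$ that depends only on the world, $k$, and $w$. For a valid seed $s$, let $Z'$ count the valid preimages of $w$ that use no discarded cell outside $C(s)$. The seed $s$ is counted, so $Z'\ge1$. Put
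$$\pi(s)=\prod_{i\in C(s)}(1-\beta_i).$$

**Lemma 4 (Surviving Preimages).**

(a) W.h.p., $Z'\ge\varepsilon\,\pi(s)Z$.

(b) Let $G$ be an event on which $s$ is valid, $\pi(s)>0$, and $Z'=1$. Then $\mathbb E[\mathbf 1_G\ln(\pi(s)Z)]\le1-\Pr[G]$.

*Proof.* Fix the world, $k$, and $w$. Let $Z^\circ$ count the valid preimages that use no discarded cell at all. By independence, each valid preimage $s$ satisfies
$$\pi(s)\,\mathbb E[1/Z']=\mathbb E\big[\mathbf 1\{s\text{ uses no discarded cell}\}/Z^\circ\big],$$
with $0/0=0$. The right sides sum over $s$ to at most $1$. Multiply by $2^{-N}Z(w)$ and sum over $w$ to get
$$\mathbb E[\pi(s)Z/Z']\le1.$$
Part (a) follows from Markov's inequality, and part (b) from $\ln a\le a-1$. ∎

### E. Collision Finders

**Design of the Finders.** All our adversaries follow one template, with independent coins for each pair $(k,s)$.

1. If $s$ is invalid, return $\bot$.
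2. *Allow* all cells in $C(s)$. Allow each other cell independently, with a probability that depends only on its type and label, on $(k,s)$, and on the answers to the queries of $H^f_k(s)$.
3. Order all seeds at random. The *candidate* $s'$ is the first valid preimage of $w$ that uses only allowed cells.
4. Return $s'$ or $\bot$, according to a rule that depends on the finder.

**Simulating the Reduction.** We may assume that $R$ never repeats a call, evaluates $H_k^f(s)$ before calling $A(k,s)$, and queries $f$ at its own output. These changes preserve locality and keep $Q$ polynomial.

In the *insertion experiment*, we draw $W$ and $\tau\sim\mu_t$, insert a cell with label $y$ and point set $P$, and run $R(y)$ with the oracles of $W^+$. A *hit* occurs when $R$ queries a point of $P$ or receives a seed that uses the new cell.

A uniform point is w.h.p. in a cell whose label is nonzero and belongs to no other cell. It lies in cell $i$ with probability at most $2q_i$. Therefore (3) gives
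$$\Pr[R\text{ inverts }f]\le2\Pr[\text{hit}]+\mathrm{negl}. \tag{8}$$

Use the same orders and the same coins for the old cells in $W$ and $W^+$. Before the first hit, every answer of $f$ is the same as in $W$. Every answer of the finder is either $\bot$ or the candidate in $W$.

The *sparse version* of a finder keeps its answer at each pair $(k,s)$ independently with probability $1/(nQ)$, and it returns $\bot$ otherwise.

**Lemma 5 (Safe Finders).** Let $(H,R)$ be fully black-box. Suppose that, for all fixed $W,\tau,y,k,s$ with $s$ valid in $W$, the answer of a finder in $W^+$ uses the new cell with probability at most $\varepsilon$. Then the average advantage of this finder is $\mathrm{negl}$.

*Proof.* Run the insertion experiment with the sparse version, and let $j=\lceil\sqrt{\log_2n}\,\rceil$. The probability that more than $j$ answers differ from $\bot$ is at most $n^{-j}$.

For each $I\subseteq\{1,\dots,Q\}$ with $|I|\le j$, simulate $R(y)$ in $W$ as follows. Answer the calls numbered by $I$ with the candidate in $W$, if there is one, and answer all other calls with $\bot$. If at most $j$ real answers differ from $\bot$, then the real run agrees with one of these simulations up to the query that causes the first hit.

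Each simulation is independent of $P$, so each of its queries to $f$ lies in $P$ with probability at most $q_\tau/v\le\varepsilon$. Each of its calls $(k,s)$ is also independent of the finder's coins at that pair. So, with probability at least $1-\varepsilon$, either $s$ is invalid in $W$ or the real answer avoids the new cell. A seed that is invalid in $W$ and avoids $P$ receives $\bot$. Hence
$$\Pr[\text{hit}]\le n^{-j}+(Q+1)^jQ\varepsilon=\mathrm{negl}.$$
By (8) and Proposition 1, the sparse version has negligible average advantage. This holds for every choice of $t=t(n)$, and hence uniformly in $t$. The advantage of the original finder is only $nQ$ times larger. ∎

## IV. A Quadratic Bound for Fully Black-Box Constructions

**Theorem 1 (Quadratic Bound).** Every fully black-box construction of a UOWHF from an arbitrary one-way function satisfies
$$M=\Omega\Big(\frac{n^2}{\log^8n}\Big),\qquad B=\Omega\Big(\frac{n^2}{\log^{10}n}\Big).$$

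**Problem Statement.** We show that $m(t)=\Omega(1/\gamma)$ for every $t$. Lemma 3 then forces $\Phi(1)$ to be large, and we bound $\Phi(1)$ in terms of $M$ and of $B$.

**Design of the Finder.** Allow all cells. Return the candidate $s'$ if every cell in $C(s')\setminus C(s)$ has load at most $\varepsilon$, and return $\bot$ otherwise. The candidate uses an inserted cell with probability $S/(r+S)$. By Lemmas 2 and 5, this finder has negligible advantage.

**Counting Refusals.** Since $\mathbb E[1/Z]\le2^{M-N}=1/2$, the candidate differs from $s$ with probability at least $1/2-\mathrm{negl}$. Let $U$ be the expected number of cells in $C(s')\setminus C(s)$ with load above $\varepsilon$. The finder almost always fails, so
$$U\ge\tfrac12-\mathrm{negl}. \tag{9}$$
The pair $(s,s')$ is exchangeable. Exchanging the two seeds and applying (5) gives
$$U=\sum_\tau\mu_t(\tau)\Big\langle\mathbb E\Big[\frac r{b+S_\tau}\,\mathbf 1\{q_\tau L(b+S_\tau)>\varepsilon\}\Big]\Big\rangle.$$

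Fix the data $(W,k,w,y,x)$ inside the brackets, and put $c=L(b)$. Let $X_\tau$ be the sum of $\min\{1,z_{x'}/b\}$ over the points that contribute to $S_\tau$. Then
$$cq_\tau-1\le\mathbb EX_\tau\le cq_\tau.$$
There are three cases.

- If $cq_\tau\le\varepsilon$, the indicator vanishes.
- If $cq_\tau>1/\varepsilon$, the inner expectation is at most $\mathbb E[1/(1+X_\tau)]$. By (1), this is $O(\varepsilon)$.
- Otherwise, $\tau$ is extreme or belongs to the set $T_1$ of its level. We bound the inner expectation by $1$.

Now let $\tau\in T_0$. Then $\Pr[S_\tau\ge b]\le\Pr[X_\tau\ge1]\le\varepsilon$. When $S_\tau<b$, the load is at least
$$q_\tau L(2b)\ge cq_\tau/2>\varepsilon2^{-\sigma-1}\ge2^{-D}.$$
So a cell of such a type is heavy with probability at least $1/2$. Apply Lemma 1 at each level, and compare with (5) for the number of heavy cells. This yields
$$U\le2\gamma\,m(t)+\mathrm{negl}. \tag{10}$$

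**Output Length.** By (9) and (10), $m(t)\ge1/(5\gamma)$ for all $t$. Integrating Lemma 3 and using (6),
$$M+1\ge\Phi(1)=\Omega(D/\gamma)=\Omega(n^2/\log^8n). \tag{11}$$

**Number of Calls.** Consider a second finder, which allows each cell outside $C(s)$ with probability $\varepsilon$ and always returns its candidate. Lemma 5 applies to it.

This finder chooses uniformly among the $Z'$ seeds of Lemma 4, with $\beta_i=1-\varepsilon$. When $Z'\ge2$ it succeeds with probability at least $1/2$, so $Z'=1$ w.h.p. Since $\pi(s)\ge\varepsilon^B$, Lemma 4(a) gives $Z\le\varepsilon^{-(B+1)}$ w.h.p. Therefore
$$\Phi(1)\le(B+1)\Delta+\mathrm{negl}.$$
Together with (11), this proves Theorem 1. ∎

## V. A Quartic Bound for Local Reductions

**Theorem 2 (Quartic Bound).** Every fully black-box construction of a UOWHF from an arbitrary one-way function with a local reduction satisfies
$$M=\Omega\Big(\frac{n^3}{\log^{11}n}\Big),\qquad B=\Omega\Big(\frac{n^4}{\log^{17}n}\Big).$$

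**Problem Statement.** The first finder of Section IV gives up when its candidate contains a dangerous cell. We now search for a collision that avoids all dangerous cells, even when such collisions are exponentially rare. We show that this search can fail only if $\Phi$ is small compared with its derivative.

### A. A Finder Tailored to the Reduction

**Design of the Finder.** Let $\nu_y(k,s)$ be the probability, over the coins of $R$, that $R(y)$ calls the adversary at $(k,s)$.

This probability depends on $f$ only through the answers to the queries of $H^f_k(s)$. Indeed, suppose that two oracles agree on these queries. By locality, a run that reaches the call $(k,s)$ with one oracle is identical, up to that call, with the other.

Define the *price* of cell $i$ at $(k,s)$ by
$$p_i=2^{\kappa+N}\nu_{y_i}(k,s)\,q_i.$$
Since $\sum_{k,s}\nu_y(k,s)=1$ for every $y$,
$$\mathbb E\sum_ip_i\le1. \tag{12}$$
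The finder allows a cell outside $C(s)$ exactly when its price is at most $\varepsilon$. It always returns its candidate. Let $Z_1$ be the number of seeds from which it chooses.

**Performance.** Before a hit, the run of $R$ equals its run in $W$, which is independent of $P$. So the first hit is a query to $f$ with negligible probability.

Otherwise, the first hit is an answer $s'$ with the new cell in $C(s')\setminus C(s)$. By (3), the probability of this event is at most
$$\frac1{1-\delta}\,\mathbb E\sum_iq_i\sum_{k,s}\nu_{y_i}(k,s)\,\mathbf 1\{i\in C(s')\setminus C(s)\}
=\frac1{1-\delta}\,\mathbb E\sum_{i\in C(s')\setminus C(s)}p_i\le2B\varepsilon.$$
By (8) and Proposition 1, the finder has negligible advantage. When $Z_1\ge2$ it succeeds with probability at least $1/2$. Hence
$$\mathbb E\ln Z_1=\mathrm{negl}. \tag{13}$$

### B. Exchanging Large Cells for Small Ones

We compare this finder with a second rule for allowing cells outside $C(s)$. The table gives the probability of being allowed under the finder's rule $a_1$ and the new rule $a_0$.

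| Cell of price $p$ | $a_0$ | $a_1$ |
|---|---|---|
| $p\le\varepsilon2^{-\sigma}$ | $1$ | $1$ |
| $\varepsilon2^{-\sigma}<p\le\varepsilon$ | $1-\gamma$ | $1$ |
| $\varepsilon<p\le1/\varepsilon$, type not extreme | $1$ | $0$ |
| all other cells | $0$ | $0$ |

For $u\in[0,1]$, allow cells independently with probability $(1-u)a_0+ua_1$. Let $Z_u$ be the resulting number of valid preimages of $w$ that use only allowed cells.

**Lemma 6 (Exchange).** $\mathbb E\ln Z_0\le\mathbb E\ln Z_1$.

*Proof.* The derivative of $\mathbb E\ln Z_u$ in $u$ is a sum over the cells $i\notin C(s)$. The term of cell $i$ is $a_1-a_0$ times the expected increase in $\ln Z_u$ caused by allowing it.

Apply (3) to this sum. A seed is valid in $W^+$ and avoids the new cell exactly when it is valid in $W$. Fix $W,k,s,y$ and the set of allowed old cells. Define $r\ge1$, $z_x$, and $S$ as before, but count only seeds whose old cells are allowed. Then
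$$\frac d{du}\mathbb E\ln Z_u=(1-\delta)\,\mathbb E\sum_\tau\mu_t(\tau)\,[a_1(\tau)-a_0(\tau)]\,g(\tau),$$
where
$$g(\tau)=\frac1{q_\tau}\,\mathbb E_P\ln\Big(1+\frac Sr\Big)=\sum_{x:\,z_x>0}\frac{z_x}v\,\mathbb E\,\frac{\ln\big(1+(z_x+S_\tau)/r\big)}{z_x+S_\tau}.$$
The function $a\mapsto\ln(1+a/r)/a$ is decreasing, and $S_\tau$ is stochastically increasing in $q_\tau$. So $g(\tau)$ is nonnegative and nonincreasing in $q_\tau$.

The new cell has price $cq_\tau$, where $c=2^{\kappa+N}\nu_y(k,s)$. By locality, $c$ depends on neither $\tau$ nor $P$, and the insertion does not change the price of any old cell. In the notation of Lemma 1, each level therefore contributes
$$\gamma\sum_{\tau\in T_0}\mu_t(\tau)g(\tau)-\sum_{\tau\in T_1}\mu_t(\tau)g(\tau).$$
Every type in $T_0$ has smaller mass than every type in $T_1$. By Lemma 1, the contribution is nonnegative. ∎

Combining Lemma 6 with (13), we obtain
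$$Z_0=1\quad\text{w.h.p.} \tag{14}$$

### C. Proof of Theorem 2

By (12), w.h.p. no cell has price above $1/\varepsilon$. In that case the rule $a_0$ forbids only cells of extreme type and a random $\gamma$ fraction of the cells in the second row of the table. We compare this rule with Lemma 4 in two ways.

**A Bound on the Number of Preimages.** Set $\beta_i=1$ for cells of extreme type and $\beta_i=\gamma$ for all others. Couple the coins so that every forbidden cell of price at most $1/\varepsilon$ is discarded. Then $Z'\le Z_0=1$ w.h.p.

W.h.p. the seed $s$ uses no extreme cell, in which case $\pi(s)\ge e^{-2\gamma B}$. Lemma 4(a) gives
$$\ln Z\le K\quad\text{w.h.p.},\qquad\text{where }K=\min\{N,\;2\gamma B+\Delta\}. \tag{15}$$

**Restriction to Heavy Cells.** Next, set $\beta_i=1$ for cells of extreme type, $\beta_i=\gamma$ for the other heavy cells, and $\beta_i=0$ for the rest. These probabilities depend only on the world, $k$, and $w$, as Lemma 4 requires. From now on, $Z'$ and $\pi(s)$ refer to this choice.

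Couple the coins so that every forbidden cell of price at most $1/\varepsilon$ that is heavy or extreme is discarded. Let $Z''$ count the valid preimages of $w$ that use some cell outside $C(s)$ which has price above $\varepsilon2^{-\sigma}$ and is not heavy. Then, w.h.p.,
$$Z'\le Z_0+Z''=1+Z''. \tag{16}$$

The price of an inserted cell does not depend on its points. So (3), Lemma 2, and (12) give
$$\mathbb E[Z''/Z]\le2^{-D}\,\mathbb E\,\#\{i\notin C(s):p_i>\varepsilon2^{-\sigma}\}\le2^{-D+\sigma+\Delta}.$$
Since $\sigma+\Delta=o(D)$, Markov's inequality yields
$$Z''\le2^{-D/2}Z\quad\text{w.h.p.} \tag{17}$$

**A Differential Inequality.** Let $G$ be the event that all of the following hold:

- $s$ is valid and uses no extreme cell;
- $h(s)\le D/(16\gamma)$;
- the inequalities in (16), (17), and Lemma 4(a) are satisfied.

By Markov's inequality,
$$1-\Pr[G]\le16\gamma\,m(t)/D+\mathrm{negl}.$$
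On $G$ we have $\pi(s)\ge e^{-2\gamma h(s)}\ge e^{-D/8}$, and so
$$Z''\le2^{-D/2}Z\le2^{-D/2}e^{D/8}\varepsilon^{-1}Z'<Z'/2.$$
With (16), this forces $Z'=1$ on $G$. Lemma 4(b) now gives
$$\mathbb E[\mathbf 1_G\ln Z]\le2\gamma\,m(t)+1-\Pr[G].$$
Outside $G$ we use (15), and we use $\ln Z\le N$ on the negligible event where (15) fails. Altogether,
$$\Phi(t)\le2\gamma\,m(t)+(K+1)\,\frac{16\gamma\,m(t)}D+\mathrm{negl}.$$
Substitute Lemma 3, and absorb the negligible term using $\Phi\ge1/2$. For an absolute constant $c_0$ and all $t\in[0,1]$,
$$\Phi(t)\le\frac{c_0\gamma\,(D+K)}{D^2}\,\Phi'(t). \tag{18}$$

**Output Length and Number of Calls.** Integrate (18) over $[0,1]$ and use (6):
$$\frac{D^2}{c_0\gamma\,(D+K)}\le\ln\frac{\Phi(1)}{\Phi(0)}\le\ln(2N)=O(\log n).$$
Since $D\le n$, it follows that
$$K=\Omega\Big(\frac{D^2}{\gamma\log n}\Big)=\Omega\Big(\frac{n^3}{\log^{11}n}\Big).$$
By the definition of $K$, we have $M+1\ge K$ and
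$$B\ge\frac{K-\Delta}{2\gamma}=\Omega\Big(\frac{n^4}{\log^{17}n}\Big).$$
This proves Theorem 2. ∎

## VI. Conclusions

Fully black-box UOWHFs need a nearly quadratic number of calls to an arbitrary one-way function, although a nearly linear number suffices for regular functions. With a local reduction they need a nearly quartic number of calls and a nearly cubic output. In particular, the $O(n^3)$-call construction behind [12] cannot be turned into a true UOWHF of comparable cost with a local reduction.

Three questions remain open. The first is the exact number of calls, which for local reductions lies between $\tilde\Omega(n^4)$ and the cost of the known constructions. The second is whether Theorem 2 holds without locality. Our proof needs the prices to be unaffected by the points of a cell that the target does not use. The third is whether Theorem 1 extends to reductions whose number of queries depends on the adversary's advantage.
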